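\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\PM}{\mathrm{pm}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\CE}{\textsc{Count-Equality}}
\newcommand{\CS}{\textsc{Cube-Sum}}

\title{A Polynomial Separation between Deterministic and\\ Randomized Dynamic Graph Algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a conditional polynomial separation between deterministic dynamic graph algorithms and randomized ones that work against an adaptive adversary. The problem is to report whether two dynamic $n$-node graphs of treewidth at most two have the same number of perfect matchings. Statically, it can be solved deterministically in near-linear time. We prove the following. (1) A deterministic algorithm with $O(n^{1/2-\epsilon})$ amortized update time needs $n^{1-o(1)}$ query time, which is the cost of recomputing from scratch. (2) Against an adversary who sees all past answers, a randomized algorithm achieves polylogarithmic update and query time. (3) Against an adversary who also sees all past random bits, a randomized algorithm achieves $O(n^{0.49})$ update time and $O(n^{0.52})$ query time. The same results hold for testing whether the adjacency matrix of a dynamic graph is singular.

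The lower bound assumes that nondeterminism gives no exponential speedup for summing an arithmetic formula over the Boolean cube. Refuting this assumption would prove that $\mathsf{E}^{\mathsf{NP}}$ has no formulas of subexponential size. Our reduction uses a deterministic dynamic algorithm in place of the verifier of a Merlin--Arthur protocol, building on Williams [CCC'16].
\end{abstract}

\section{Introduction}

A dynamic graph algorithm answers questions about a graph whose edges are inserted and deleted over time. Many problems in this area have followed the same path. The first fast algorithm is randomized and assumes that the updates are fixed in advance. A later algorithm tolerates an adversary who reacts to it, and eventually the randomness is removed altogether. Following~\cite{BKSW24}, we distinguish three kinds of adversaries.

\smallskip\noindent
{\bf Oblivious:} The operations are chosen before the algorithm starts.

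\smallskip\noindent
{\bf Output-adaptive:} The next operation may depend on all the answers given so far.

\smallskip\noindent
{\bf Fully adaptive:} The next operation may also depend on all the random bits used so far.

\smallskip
The rounding of dynamic fractional matchings is one example. Arar et al.~\cite{ACCSW18} handled an oblivious adversary, Wajc~\cite{Wajc20} handled a fully adaptive one, and Bhattacharya and Kiss~\cite{BK21} gave a deterministic scheme. Bhattacharya and Kiss placed their result within a broader question: is there a gap between deterministic algorithms and randomized algorithms that withstand an adaptive adversary? They pointed out that the available lower bound techniques could not tell the two apart.

We show that there is a polynomial gap, for both kinds of adaptive adversaries, under a hypothesis about nondeterministic algorithms. The problem that exhibits it concerns matchings in very simple graphs. Let $\PM(G)$ denote the number of perfect matchings in $G$.

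\smallskip\noindent
{\bf The \CE{} problem:} Two $n$-node graphs $G_1$ and $G_2$ undergo edge insertions and deletions, and they always have treewidth at most two. A query asks whether $\PM(G_1)=\PM(G_2)$.

\smallskip\noindent
{\bf The hypothesis:} In the \CS{} problem, the input is an arithmetic formula $F$ with $N$ variables and $s$ leaves, and the output is $\Sigma(F):=\sum_{a\in\{0,1\}^N}F(a)$. Let $\gamma^*$ be the infimum of all $\gamma$ for which \CS{} has a {\em nondeterministic} algorithm with running time $2^{\gamma N}\cdot\poly(s)$. Exhaustive summation gives $\gamma^*\le 1$, and we know of no better bound.

\begin{hypothesis}\label{hyp}
$\gamma^*=1$.
\end{hypothesis}

Our main result is the following theorem. Only its first part is conditional.

\begin{theorem}\label{th:main}
Fix constants $\epsilon>0$ and $\alpha\in(0,1)$. The following hold for \CE.
\begin{enumerate}
\item Under Hypothesis~\ref{hyp}, no deterministic algorithm has polynomial preprocessing time, $O(n^{1/2-\epsilon})$ amortized update time and $O(n^{1-\epsilon})$ amortized query time. This holds even if the graphs are bipartite and have maximum degree three.
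\item There is a randomized algorithm against an output-adaptive adversary with polylogarithmic amortized update and query time.
\item There is a randomized algorithm against a fully adaptive adversary with $O(n^{\alpha})$ amortized update time and $O(n^{1-\alpha+\epsilon})$ query time.
\item The static problem can be solved deterministically in $\tO(n)$ time.
\end{enumerate}
\end{theorem}

Parts (1) and (2) give an exponential gap against output-adaptive adversaries. Parts (1) and (3) give a nearly quadratic gap in query time against fully adaptive adversaries, at any update time slightly below $\sqrt n$. Part (4) shows that both gaps are caused by the updates, since randomness saves at most polylogarithmic factors on a static input.

\smallskip\noindent
{\bf On the strength of the hypothesis:} Hypothesis~\ref{hyp} is a weakening of the nondeterministic strong exponential time hypothesis (NSETH)~\cite{CGIMPS16}, in the spirit of~\cite{AHVW16}. NSETH concerns the unsatisfiability of $k$-CNFs, and we do not use it, in view of the recently reported refutation of ETH (see~\cite{ETH26}). Hypothesis~\ref{hyp} concerns counting, and it allows formulas of any depth and even of exponential size. By a known argument, which we recall in Appendix~\ref{app:barrier}, its failure would settle a long-standing problem in circuit complexity.

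\begin{proposition}\label{prop:barrier}
If $\gamma^*<1$, then some language in $\mathsf{E}^{\mathsf{NP}}$ has no Boolean formulas of size $2^{o(m)}$ on inputs of length $m$. In particular, $\mathsf{E}^{\mathsf{NP}}$ is not contained in non-uniform $\mathsf{NC}^1$.
\end{proposition}

The exponential gap would also survive a moderate failure of the hypothesis. By the next theorem, which is unconditional, deterministic algorithms need polynomial time whenever $\gamma^*>2/3$.

\begin{theorem}\label{th:weak}
Let $\tau\ge 0$. Suppose that a deterministic algorithm for \CE{} can be initialized on edgeless graphs in $O(n^{1+\tau})$ time, and has $O(n^{\tau})$ amortized update time and $O(n^{1/2+\tau})$ amortized query time. Then $\gamma^*\le 2(1+\tau)/3$.
\end{theorem}

\noindent
{\bf Further implications:} There are two obvious deterministic strategies. One maintains both counts exactly, and the other recomputes them at every query. When the counts have at most $\sqrt n$ bits, nothing is polynomially better than choosing one of the two. Part (1) of Theorem~\ref{th:main} follows from the case $\beta=1/2$ below.

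\begin{theorem}\label{th:tight}
Fix $\beta\in(0,1/2]$ and $\epsilon>0$. Consider \CE{} on bipartite graphs of maximum degree three that always have at most $2^{n^\beta}$ perfect matchings.
\begin{enumerate}
\item Deterministically, one can achieve $\tO(n^\beta)$ amortized update time with $O(1)$ query time. One can also achieve $\tO(1)$ update time with $\tO(n)$ query time.
\item Under Hypothesis~\ref{hyp}, no deterministic algorithm has polynomial preprocessing time, $O(n^{\beta-\epsilon})$ amortized update time and $O(n^{1-\epsilon})$ amortized query time.
\end{enumerate}
\end{theorem}

The separation extends to two questions about a single graph. The second is a special case of maintaining the rank of a matrix over the rationals~\cite{FF09}.

\begin{theorem}\label{th:variants}
Theorems~\ref{th:main} and~\ref{th:weak} also hold for each of the following queries about one dynamic graph of treewidth at most two.
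\begin{enumerate}
\item Does a designated edge lie in exactly half of the perfect matchings?
\item Is the adjacency matrix singular over the rationals?
\end{enumerate}
\end{theorem}

\noindent
{\bf Perspective:} Oblivious and adaptive adversaries were conditionally separated by Beimel et al.~\cite{BKMNSS22}, and for natural graph problems by Bernstein et al.~\cite{BBFKS25}. Those lower bounds apply to randomized algorithms as well. Lower bounds specific to deterministic algorithms are known when the input is accessed through an oracle~\cite{BEFHJMW23}. Very recently, unconditional ones were proved for dictionaries~\cite{Dict1,Dict2}, where the gap is at most logarithmic. To the best of our knowledge, Theorem~\ref{th:main} is the first polynomial separation between deterministic and adaptive randomized algorithms for a dynamic graph problem with explicit input.

The closest earlier work is in the static setting. Williams~\cite{Williams16} gave a Merlin--Arthur protocol for \CS{} that runs in $2^{N/2}\cdot\poly(s)$ time. He deduced that a truly subquadratic deterministic identity test for univariate arithmetic circuits would refute NSETH and imply circuit lower bounds. Chen and Tell~\cite{CT21} used this protocol to show that derandomization conditionally needs a polynomial overhead. Chukhin et al.~\cite{CGGM26} recently obtained further circuit lower bounds through identity testing. These static arguments cannot be applied directly to a problem that, like ours, is statically easy.

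Our results have three limitations. The lower bounds are conditional, as are the other known polynomial lower bounds for general dynamic graph algorithms. They also apply to zero-error algorithms, so they do not separate Las Vegas from deterministic algorithms. Finally, they concern exact counting, and they say nothing about the remaining gap for maximal matching~\cite{BBKS25,CKS26}.

\smallskip\noindent
{\bf Our Techniques:} The reduction splits the cube into blocks of about $n$ points, and arranges each block as a $\sqrt n\times\sqrt n$ table. Interpolating along the rows and then adding the rows gives a polynomial of degree about $\sqrt n$, from which the sum of the block can be read. This is the square-root protocol of Aaronson and Wigderson~\cite{AW09}, combined with the interpolation of~\cite{Williams16}. We construct a graph $G_1$ in which the {\em digits} of $\PM(G_1)$ are the coefficients of this polynomial. Moving to the next block changes only about $\sqrt n$ edges. A nondeterministic machine guesses the digits, writes them into $G_2$, and checks them with one query. It thus accounts for about $n$ points with about $\sqrt n$ updates.

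Both randomized algorithms compare the two counts modulo a random prime. Against an output-adaptive adversary the prime can be kept secret and reused. Against a fully adaptive adversary every query needs a new prime, so we must evaluate large parts of the graph modulo a prime that was unknown when they were processed. For this we adapt the polynomial evaluation method of Kedlaya and Umans~\cite{KU11}. The resulting algorithm handles its updates deterministically.

\section{Notations and Preliminaries}

All graphs are simple and undirected. A graph of treewidth at most two on $m$ nodes has at most $2m$ edges. Dynamic algorithms run on a word RAM with $\Theta(\log n)$-bit words, and $\tO(\cdot)$ hides factors polylogarithmic in $n$. An algorithm has preprocessing time $P$, amortized update time $T_u$ and amortized query time $T_q$ if, from any valid initial input, it handles $a$ updates and $b$ queries in total time $P+aT_u+bT_q$. Each answer of our randomized algorithms is correct with probability $1-n^{-c}$, for any desired constant $c$. The adversary is computationally unbounded.

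An {\em arithmetic formula} is a rooted binary tree whose internal gates are $+$ or $\times$, and whose leaves are variables or constants from $\{-1,0,1\}$. We assume that $s\ge N$, since unused variables can be removed. A nondeterministic algorithm {\em computes} a value if at least one run produces an output and every output is correct. Its running time is measured on a RAM.

A {\em tree decomposition} of $G$ is a rooted tree in which each vertex $t$, called a {\em bag}, carries a set $V_t$ of nodes of $G$. Every edge of $G$ lies inside some $V_t$, and the bags containing any given node form a nonempty connected subtree. We use the following result of Korhonen, specialized to treewidth two (see also Bodlaender~\cite{Bod93}).

\begin{theorem}[\cite{Kor25}]\label{th:td}
Let $G$ be an initially edgeless dynamic graph on $n$ nodes whose treewidth is always at most two. We can deterministically and explicitly maintain a binary tree decomposition of $G$ with depth $O(\log n)$ and $|V_t|=O(1)$ for all $t$. The total time for $a$ updates is $O(n+a\log n)$.
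\end{theorem}

\section{Static Encoding of a Formula by Perfect Matchings}
\label{sec:gadget}

A {\em bit formula} is an arithmetic formula in which every leaf is $0$ or $1$. We now represent its value as a number of perfect matchings. The construction is a bounded-degree version of Valiant's translation of formulas into permanents~\cite{Val79}.

\begin{lemma}\label{lm:gadget}
Given a bit formula with $m$ leaves, we can construct in $O(m)$ time a graph $X$ such that:
\begin{enumerate}
\item $X$ is bipartite, has an even number $O(m)$ of nodes, has maximum degree at most three, and has treewidth at most two.
\item $\PM(X)$ is the value of the formula.
\item Changing one leaf of the formula changes $X$ by one edge insertion or deletion.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a graph a {\em gadget} if it is bipartite with equal sides, it has nonadjacent terminals $x$ on the left and $y$ on the right, and its {\em interior} (the graph without $x$ and $y$) has exactly one perfect matching. We use three constructions.

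\smallskip\noindent
{\em Leaf.} Take the path $x,x',y',y$, and include the edge $(x,x')$ iff the leaf is $1$. This is a gadget whose number of perfect matchings is the value of the leaf. Let $W$ denote the gadget for the value $1$.

\smallskip\noindent
{\em Series.} For gadgets $X$ and $Y$, let $X\cdot Y$ be their disjoint union plus the link $(y_X,x_Y)$, with terminals $x_X$ and $y_Y$. Since $X$ has an even number of nodes, no perfect matching uses the link. Hence $\PM(X\cdot Y)=\PM(X)\PM(Y)$. Since $X-x_X$ has an odd number of nodes, every perfect matching of the new interior does use the link. What remains to be matched is the interiors of $X$ and $Y$, so $X\cdot Y$ is a gadget.

\smallskip\noindent
{\em Parallel.} Let $X\parallel Y$ be obtained by identifying $x_X$ with $x_Y$ and $y_X$ with $y_Y$. Its interior is the disjoint union of the two interiors, so it is a gadget. Each of the two interiors has an even number of nodes, and so a perfect matching sends both terminals into the same one. Hence $\PM(X\parallel Y)=\PM(X)+\PM(Y)$.

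\smallskip
We translate a product gate into $X\cdot Y$ and a sum gate into $W\cdot(X\parallel Y)\cdot W$. By induction, the terminals of every translated subformula have degree at most one, and all degrees are at most three. If all leaves are $1$, then the graph is two-terminal series-parallel and has treewidth at most two. Every other setting of the leaves gives a subgraph of this graph.
\end{proof}

An {\em $m$-bit register} is the bit formula $a_0+(1+1)\times(a_1+(1+1)\times(a_2+\cdots))$ on leaves $a_0,\dots,a_{m-1}$. It has $O(m)$ leaves in total, and its value can be set to any integer in $[0,2^m)$.

\section{Lower Bound for Deterministic Dynamic Algorithms}
\label{sec:lower}

Our lower bounds all follow from one reduction.

\begin{lemma}\label{lm:reduction}
There is an absolute constant $C\ge 1$ for which the following holds. Let $F$ be an arithmetic formula with $N$ variables and $s$ leaves. Let $1\le k\le r$ be integers with $k+r\le N$, and put $D:=2^k$ and $R:=2^r$. Let $n\ge Cs^3RD$ be even. Then a nondeterministic algorithm can compute $\Sigma(F)$ using one instance of \CE{} on $n$-node graphs, such that on every run:
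\begin{enumerate}
\item There are at most $2^N/(RD)$ rounds, each with $O(s^3R)$ updates and one query.
\item At all times, both graphs are bipartite, have maximum degree at most three and treewidth at most two, and have fewer than $2^{Cs^3D}$ perfect matchings.
\item The time spent outside the \CE{} instance is $(n+2^N/D)\cdot\poly(s)$.
\end{enumerate}
\end{lemma}

We first describe the algorithm and then prove the lemma. We will twice use the following fact.

\begin{claim}\label{cl:norm}
Replace the leaves of a formula with $s$ leaves by polynomials in $\mathbb{Z}[z]$. Suppose that each of them has degree at most $d$ and $\ell_1$-norm of coefficients at most $M$, where $M\ge 2$. Then the resulting polynomial has degree at most $sd$ and norm at most $M^s$.
\end{claim}

\begin{proof}
Use induction on $s$. The norm is subadditive and submultiplicative, and $M^a+M^b\le M^{a+b}$ for all $a,b\ge 1$. The degree at a gate is at most the sum of the bounds for its two children.
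\end{proof}

\noindent
{\bf Preprocessing:} Claim~\ref{cl:norm} gives $|\Sigma(F)|\le 2^{N+s}$. We guess a prime $p$ with $2^{N+s+1}<p<2^{N+s+2}$, and verify that it is prime in $\poly(s)$ time~\cite{AKS04}. It suffices to find $\Sigma(F)$ modulo $p$.

Write an assignment to the variables as $(u,v,w)\in\{0,1\}^k\times\{0,1\}^r\times\{0,1\}^{N-k-r}$. Since $p>D$, for each $i\in[1,k]$ we can interpolate a polynomial $\psi_i(z)$ of degree less than $D$, with coefficients in $\{0,\dots,p-1\}$, such that
\begin{equation}\label{eq:psi}
\psi_i(j)\equiv(\text{the $i$-th bit of $j$})\pmod p\qquad\text{for all integers }0\le j<D.
\end{equation}
Let $\psi:=(\psi_1,\dots,\psi_k)$. Let $F^+$ be obtained from $F$ by replacing every leaf $-1$ by $p-1$. For each $w$, define a polynomial {\em over the integers}:
\begin{equation}\label{eq:Q}
Q_w(z):=\sum_{v\in\{0,1\}^r}F^+(\psi(z),v,w).
\end{equation}
The algorithm does not compute these polynomials. It does compute $\sigma_i:=\sum_{j=0}^{D-1}j^i \bmod p$ for all $0\le i<sD$, where $0^0=1$. It also sets
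\[
L:=r+s(N+s+2+k),\qquad Z:=2^L,\qquad B:=sDL.
\]
Note that $L=O(s^2)$, $B=O(s^3D)$ and $R(pD)^s<Z$.

Next we build a bit formula $\Phi_1$ for the integer $Q_w(Z)$, initially with $w=0$. It is the sum of $R$ copies of $F^+$, one for each $v$. In the copy for $v$, the leaves are treated as follows.
\begin{itemize}
\item Each occurrence of $u_i$ becomes a separate $DL$-bit register holding $\psi_i(Z)$. The bits of this number are those of the coefficients of $\psi_i$, written in blocks of length $L$.
\item Each leaf $p-1$ becomes an $L$-bit register holding $p-1$.
\item Each occurrence of a variable of $v$ or $w$ becomes a leaf holding its value. We call the leaves that come from $w$ {\em switches}.
\end{itemize}
Thus $\Phi_1$ has $O(RsDL)=O(s^3RD)$ leaves, of which at most $sR$ are switches. Let $\Phi_2$ be a $B$-bit register. Let $G_1$ and $G_2$ be the graphs given by Lemma~\ref{lm:gadget} for $\Phi_1$ and $\Phi_2$, each padded to $n$ nodes with isolated edges. This is possible when $C$ is large enough, and the padding does not change the counts.

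\smallskip\noindent
{\bf Implementing the round for a given $w$:} There is one round for each $w\in\{0,1\}^{N-k-r}$.
\begin{enumerate}
\item Set the switches of $\Phi_1$ according to $w$, and update $G_1$.
\item Guess an integer $g\in[0,2^B)$, write it into $\Phi_2$, and update $G_2$.
\item Query whether $\PM(G_1)=\PM(G_2)$. If not, halt without output.
\item Write $g=\sum_{i<sD}g_iZ^i$ with $0\le g_i<Z$, and add $\sum_i g_i\sigma_i$ to a running total modulo $p$.
\end{enumerate}
After the last round, output the representative of the total in $(-p/2,p/2)$.

\begin{claim}\label{cl:digits}
The polynomial $Q_w$ has degree less than $sD$, and its coefficients lie in $[0,Z)$. Furthermore, the value of $\Phi_1$ is less than $2^B$ under every setting of the switches.
\end{claim}

\begin{proof}
Fix any setting of the switches, even one in which two occurrences of a variable disagree. Consider the sum in~(\ref{eq:Q}) with these values at the switches. Every leaf is a polynomial with nonnegative coefficients, degree less than $D$ and norm at most $pD$. By Claim~\ref{cl:norm}, the sum has degree less than $sD$, and its coefficients are nonnegative and add up to at most $R(pD)^s<Z$. Its value at $Z$ is therefore less than $Z^{sD}=2^B$.
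\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:reduction}]
By Lemma~\ref{lm:gadget}, a run passes step 3 iff $g=Q_w(Z)$. By Claim~\ref{cl:digits}, this guess is available, and its digits $g_i$ are the coefficients of $Q_w$. By~(\ref{eq:psi}) and~(\ref{eq:Q}), step 4 then adds
\[
\sum_i g_i\sigma_i\;\equiv\;\sum_{j=0}^{D-1}Q_w(j)\;\equiv\;\sum_{u,v}F(u,v,w)\pmod p.
\]
Hence some run produces an output, and every output equals $\Sigma(F)$.

A round makes at most $sR+B=O(s^3R)$ updates, because $D\le R$. This proves part (1). Part (2) follows from Lemma~\ref{lm:gadget} and Claim~\ref{cl:digits}, which also cover the graphs that arise in the middle of a round. For part (3), Lagrange interpolation and the power sums take $D^2\cdot\poly(s)$ time, and $D^2\le n$. Building the graphs takes $n\cdot\poly(s)$ time. Each round takes $R\cdot\poly(s)$ time.
\end{proof}

\begin{proof}[Proof of part (2) of Theorem~\ref{th:tight} and part (1) of Theorem~\ref{th:main}]
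Suppose that such an algorithm exists, with preprocessing time $O(n^c)$ for some $c\ge 1$. We may assume that $\epsilon\le\beta$ and that $N$ is large. Apply Lemma~\ref{lm:reduction} with
\[
k:=\lfloor \beta N/(2c)\rfloor,\qquad r:=\lfloor k(1/\beta-1)\rfloor,
\]
and with $n$ the smallest even integer that is at least $(Cs^3D)^{1/\beta}$. Since $\beta\le 1/2$, we have $r\ge k$. We also have $RD\le D^{1/\beta}\le 2RD$ and $D^{1/\beta}\le 2^{N/(2c)}$. In particular, $k+r\le N$ and $n\ge Cs^3RD$. Since $n^\beta\ge Cs^3D$, the promise on the counts always holds.

The preprocessing takes $2^{N/2}\cdot\poly(s)$ time. The amortized cost of a round is
\[
O(s^3R\cdot n^{\beta-\epsilon}+n^{1-\epsilon})\;\le\; RD\cdot D^{-\epsilon/\beta}\cdot\poly(s).
\]
Summing over the rounds and adding the time from part (3) of the lemma, we get a total of
\[
\left(2^{N/2}+2^ND^{-\epsilon/\beta}\right)\cdot\poly(s)\;\le\;2^{(1-\epsilon/(2c))N}\cdot\poly(s).
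\]
This gives $\gamma^*<1$, contrary to Hypothesis~\ref{hyp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:weak}]
Apply Lemma~\ref{lm:reduction} with $k=r=\lfloor N/3\rfloor$ and $n=\Theta(s^3D^2)$. Build the initial graphs by $O(n)$ insertions, in $O(n^{1+\tau})$ amortized time. There are $O(D)$ rounds, each of amortized cost $O(s^3Dn^\tau+n^{1/2+\tau})$. The total time is $D^{2+2\tau}\cdot\poly(s)\le 2^{2(1+\tau)N/3}\cdot\poly(s)$.
\end{proof}

Both proofs also apply to zero-error algorithms with expected time bounds. The nondeterministic machine guesses the random bits, and halts without output if the time exceeds twice its expected bound.

\section{Dynamically Comparing the Counts}
\label{sec:upper}

In this section we prove the upper bounds. We describe the data structures for one graph $G$, and we run one copy on each of $G_1$ and $G_2$.

\subsection{The Tables and the Deterministic Algorithms}

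We maintain the decomposition of Theorem~\ref{th:td}, and for each node the list of bags that contain it. We store the edges in a balanced search tree. For a bag $t$, let $I_t$ be the set of nodes that appear in some descendant of $t$ but not in $V_t$. The definition of a tree decomposition implies two facts. Every bag containing a node of $I_t$ is a proper descendant of $t$, and all neighbors of $I_t$ lie in $I_t\cup V_t$.

For $S\subseteq V_t$, let $f_t(S)$ be the number of matchings that cover exactly $I_t\cup S$ and use only edges with an endpoint in $I_t$. We call $f_t$ the {\em table} of $t$. It has $O(1)$ entries, each with $O(|I_t|+1)$ bits. If $I_t=\emptyset$, then the table is {\em trivial}: $f_t(\emptyset)=1$ and all other entries are $0$.

\begin{claim}\label{cl:dp}
The table of a bag can be computed from the tables of its children using $O(1)$ adjacency tests, additions and multiplications. In the same way, $\PM(G)$ can be computed from the table of the root.
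\end{claim}

\begin{proof}
Let $U$ be the union of $V_t$ and the sets $V_c$ of the children $c$ of $t$. Then $I_t$ is the disjoint union of $U\setminus V_t$ and the sets $I_c$. A matching counted by $f_t(S)$ splits uniquely into the edges touching each $I_c$ and a remaining matching $M$ in $G[U]$ that has no edge inside $V_t$. Hence $f_t(S)=\sum\prod_c f_c(S_c)$, where the sum is over all such $M$ and all $S_c\subseteq V_c$ for which the endpoints of $M$ and the sets $S_c$ partition $(U\setminus V_t)\cup S$. At the root $t$, we have $\PM(G)=\sum_{S}f_t(S)\cdot\PM(G[V_t\setminus S])$.
\end{proof}

\begin{claim}\label{cl:static}
At any time, we can compute all the nontrivial tables exactly in $\tO(n)$ time. They have $\tO(n)$ bits in total.
\end{claim}

\begin{proof}
For each node, pick one bag that contains it, and collect that bag and its ancestors. This gives $O(n\log n)$ bags, including every $t$ with $I_t\ne\emptyset$. It also shows that $\sum_t|I_t|=O(n\log n)$. We process these bags bottom-up, using Claim~\ref{cl:dp} and near-linear time integer multiplication.
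\end{proof}

After an update to an edge $(u,v)$, say that a bag is {\em touched} if it was just created, or if its node set or its set of children changed. We also touch one bag containing $u$ and one containing $v$. A bag is {\em affected} if it is a touched bag or an ancestor of one.

\begin{claim}\label{cl:affected}
An update affects $\tO(1)$ bags, and they can be listed in $\tO(1)$ time. Both bounds are amortized, with an additive total of $\tO(n)$. The table of an unaffected bag does not change.
\end{claim}

\begin{proof}
The number of touched bags is at most two plus the time spent by the algorithm of Theorem~\ref{th:td}. Each of them has $O(\log n)$ ancestors. If $t$ is unaffected, then its subtree is unchanged, and so is $I_t$. Furthermore, $u\notin I_t$, since otherwise the touched bag containing $u$ would be a descendant of $t$. Similarly, $v\notin I_t$. So the edges incident on $I_t$ are also unchanged.
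\end{proof}

\begin{proof}[Proof of part (4) of Theorem~\ref{th:main} and part (1) of Theorem~\ref{th:tight}]
For a static graph, we insert its $O(n)$ edges and apply Claim~\ref{cl:static}. Doing this at every query gives $\tO(1)$ update time and $\tO(n)$ query time. Alternatively, we store all tables modulo $2^{\lfloor n^\beta\rfloor+1}$. After an update, we recompute the affected tables bottom-up and compare the two counts. This takes $\tO(n^\beta)$ amortized time, and under the promise the residues equal the counts.
\end{proof}

\subsection{Output-Adaptive Adversary}

We use standard fingerprinting~\cite{KR87}. Fix a large constant $c$. A {\em random prime} is a uniformly random prime in $[n^c,2n^c]$. We sample it by testing $O(\log^2 n)$ random integers, and we include the polynomially small probability of finding none in the error. The two counts are at most $2^{2n}$, so a nonzero difference between them has at most $2n$ prime factors. Hence, for graphs chosen independently of a random prime $p$,
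\begin{equation}\label{eq:error}
\Pr\big[\PM(G_1)\ne\PM(G_2)\text{ and }\PM(G_1)\equiv\PM(G_2)\!\!\pmod p\big]=\tO(n^{1-c}).
\end{equation}

\begin{proof}[Proof of part (2) of Theorem~\ref{th:main}]
We work in phases of $n$ operations. At the start of a phase, we draw a random prime $p$ and compute the tables modulo $p$ by Claim~\ref{cl:static}. After an update we recompute the affected tables modulo $p$, and on a query we compare the two residues. Each operation takes $\tO(1)$ amortized time.

For correctness, fix the history before the phase and the random bits of the adversary. Consider the sequence of operations that the adversary would issue in this phase if every answer were correct. This sequence does not depend on $p$, and the real sequence agrees with it up to and including the first wrong answer. By~(\ref{eq:error}) and a union bound, the phase contains a wrong answer with probability $\tO(n^{2-c})$.
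\end{proof}

\subsection{Fully Adaptive Adversary}

An adversary who knows $p$ can make the two counts differ by exactly $p$. We therefore draw a new prime for every query. The next lemma lets us reduce a stored integer modulo that prime without reading the whole integer. Its proof is the multimodular method of~\cite{KU11}, together with the observation that the stored tables do not depend on the modulus.

\begin{lemma}\label{lm:residue}
Fix constants $c\ge 1$ and $\eta>0$. A nonnegative integer $A$ with $b=O(n)$ bits can be deterministically preprocessed in $\tO(b^{1+\eta})$ time, so that for any integer $2\le p\le 2n^c$ we can find $A\bmod p$ in $\tO(1)$ time.
\end{lemma}

\begin{proof}
Let $\lambda:=C'\log^2n$ for a large constant $C'$, and let $d:=\lceil\lambda^{1/\eta}\rceil$. Let $m$ be the smallest positive integer with $d^m\ge b$. Then $m=O(\log n)$ and $d^m\le bd$. Let $A_j$ be the $j$-th bit of $A$, and let $j_0,\dots,j_{m-1}$ be the base-$d$ digits of $j$. Define
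\[
h(z_0,\dots,z_{m-1}):=\sum_{j<b}A_j\,z_0^{j_0}\cdots z_{m-1}^{j_{m-1}},\qquad\text{so that}\qquad A=h\big(2,2^d,\dots,2^{d^{m-1}}\big).
\]
For every prime $q\le d\lambda$, we tabulate $h$ modulo $q$ on all of $\mathbb{F}_q^m$. We do this by substituting for one variable at a time. Every intermediate table has at most $(d\lambda)^m\le d^{m(1+\eta)}\le(bd)^{1+\eta}$ entries, and each entry takes $O(d)$ operations. Since $d$, $m$ and $\lambda$ are polylogarithmic, the total time is $\tO(b^{1+\eta})$.

Given $p$, we compute $a_i:=2^{d^i}\bmod p$ for $0\le i<m$ by repeated squaring. The integer $H:=h(a_0,\dots,a_{m-1})$ is congruent to $A$ modulo $p$, and $0\le H\le d^mp^{dm}=2^{O(d\log^2n)}$. By Chebyshev's bound, the product of the primes $q\le d\lambda$ is $2^{\Omega(d\lambda)}$, which exceeds $H$ when $C'$ is large. We look up $H\bmod q$ for each $q$, recover $H$ by Chinese remaindering, and reduce it modulo $p$.
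\end{proof}

\begin{proof}[Proof of part (3) of Theorem~\ref{th:main}]
Let $\eta:=\epsilon/3$ and $K:=n^{1-\alpha+2\eta}$. The algorithm again works in phases.

\smallskip\noindent
{\em Starting a phase.} We unmark all bags, compute the nontrivial tables exactly by Claim~\ref{cl:static}, and apply Lemma~\ref{lm:residue} to each of their entries. This takes $\tO(n^{1+\eta})$ time.

\smallskip\noindent
{\em Handling an update.} We update the decomposition and mark the affected bags. If at least $K$ marks have been made in the current phase, we start a new one. By Claim~\ref{cl:affected}, the amortized update time is $\tO(1+n^{1+\eta}/K)=O(n^\alpha)$.

\smallskip\noindent
{\em Handling a query.} We draw a random prime $p$ and compute the table of the root modulo $p$ recursively. At a marked bag, we recurse on the children and apply Claim~\ref{cl:dp}. An unmarked bag has the same table as at the start of the phase. That table is either trivial or available modulo $p$ from Lemma~\ref{lm:residue}. The recursion visits $O(K)$ bags, so the query takes $\tO(K)=O(n^{1-\alpha+\epsilon})$ time. We report whether the two residues agree.

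\smallskip
The prime is drawn after the graphs have been fixed, and it is never used again. Hence~(\ref{eq:error}) bounds the error probability even when we condition on all earlier random bits.
\end{proof}

\appendix
\section*{Appendix}

\section{Proof of Proposition~\ref{prop:barrier}}
\label{app:barrier}

This is the argument of Williams~\cite{Williams13}, in the form used for formulas in~\cite{AHVW16,Williams16}. Suppose that \CS{} can be computed nondeterministically in $O(2^{\gamma N}s^c)$ time, where $\gamma<1$ and $c\ge 1$. By the nondeterministic time hierarchy theorem, there is a language $\mathcal{L}$ in $\mathsf{NTIME}(2^m)$ that is not in $\mathsf{NTIME}(2^{\gamma'm})$ for any $\gamma'<1$. The machine model does not matter here, since a nondeterministic Turing machine simulates a nondeterministic RAM with polylogarithmic overhead~\cite{GS89}.

We use the local reduction of~\cite[Theorem 1]{JMV15}. It associates with each input $x$ of length $m$ a 3-CNF $\phi_x$ that is satisfiable iff $x\in\mathcal{L}$. The clauses of $\phi_x$ are indexed by strings of $N=m+O(\log m)$ bits, and its variables by strings of $O(m)$ bits. Each bit of the description of a clause is computed from its index by a formula that can be constructed in $\poly(m)$ time.

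Consider the language of pairs $(x,j)$ such that $\phi_x$ is satisfiable and its lexicographically first satisfying assignment sets variable $j$ to $1$. This language is in $\mathsf{E}^{\mathsf{NP}}$. Suppose that it has formulas of subexponential size, and choose $\delta>0$ with $\gamma+c\delta<1$. For every sufficiently long $x\in\mathcal{L}$, some satisfying assignment of $\phi_x$ is then the truth table of a formula of size at most $2^{\delta m}$.

To decide $\mathcal{L}$, we guess a formula of this size. From three copies of it we build a Boolean formula of size $2^{\delta m}\poly(m)$ that takes a clause index and tells whether that clause is violated. We make it arithmetic by using De Morgan's laws, replacing $\wedge$ by $\times$, and replacing $\neg a$ by $1+(-1)\times a$. We accept iff its sum over the cube is computed to be $0$. This decides $\mathcal{L}$ nondeterministically in $2^{(\gamma+c\delta)m}\poly(m)$ time, which is a contradiction. \qed

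\section{Proof of Theorem~\ref{th:variants}}

Let $X$ and $Y$ be the gadgets for $\Phi_1$ and $\Phi_2$ in Section~\ref{sec:lower}, before the padding. For each of the two problems, we combine them into one graph whose query is equivalent to $\PM(X)=\PM(Y)$. In both cases the graph is bipartite, has maximum degree at most three and has treewidth at most two. Padding it with isolated edges does not change the answer. So Lemma~\ref{lm:reduction} and the lower bounds carry over, with a larger constant $C$.

\subsection{An Edge in Half of the Perfect Matchings}

\noindent
{\bf Lower bound:} Take $X\parallel(W\cdot Y)$, and let $e$ be the edge of $W$ at the left terminal. Exactly $\PM(Y)$ perfect matchings contain $e$, and exactly $\PM(X)$ do not.

\smallskip\noindent
{\bf Upper bounds:} We run the algorithms of Section~\ref{sec:upper} on $G$ and $G-e$, and compare $\PM(G)$ with $2\,\PM(G-e)$.

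\subsection{Singularity of the Adjacency Matrix}

\noindent
{\bf Lower bound:} Write the biadjacency matrix of a gadget, with the row of $x$ and the column of $y$ first, as
\[
M=\begin{pmatrix}0&\rho\\ \chi&J\end{pmatrix}.
\]
The interior has a unique perfect matching, so $\det J=\pm1$. Hence $\det M=\pm\theta$, where $\theta:=\rho J^{-1}\chi$. For a leaf, $\theta$ is its bit. For a parallel composition, $J$ is block diagonal, so $\theta(X\parallel Y)=\theta(X)+\theta(Y)$.

For a series composition $X\cdot Y$, we solve $J\xi=\chi$ by blocks. The interior rows of $Y$ give $\xi_Y=J_Y^{-1}\chi_Y$. The row of $x_Y$ then gives $\xi(y_X)=-\theta(Y)$. Finally, the interior rows of $X$ give $\xi_X=\theta(Y)J_X^{-1}\chi_X$. So $\theta(X\cdot Y)=\rho_X\xi_X=\theta(X)\theta(Y)$. By induction, $\theta=\PM$ for all the gadgets of Lemma~\ref{lm:gadget}.

Let $Y^-$ be obtained from $Y$ by attaching a new path $x,x',x_Y$ and making $x$ the left terminal. This is again a gadget, and the same calculation gives $\theta(Y^-)=\xi(x')=-\theta(Y)$. Thus the biadjacency matrix of $X\parallel Y^-$ has determinant $\pm(\PM(X)-\PM(Y))$. The determinant of the adjacency matrix is, up to sign, the square of this number.

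\smallskip\noindent
{\bf Upper bounds:} Replace each edge of $G$ by two opposite arcs. The determinant of the adjacency matrix is $(-1)^n$ times the sum, over all directed cycle covers, of $(-1)^{\text{number of cycles}}$. For a bag $t$, consider the sets of arcs such that every arc has an endpoint in $I_t$, every node of $I_t$ has in-degree and out-degree one, and every node of $V_t$ has in-degree and out-degree at most one. Such a set defines a partial injection on $V_t$, obtained by following the arcs from a node of $V_t$ until $V_t$ is reached again.

For each partial injection, the table of $t$ now stores the sum of $(-1)^{\text{number of cycles inside }I_t}$ over the corresponding sets. There are $O(1)$ entries, each with $O(|I_t|+1)$ bits. Split a set of arcs as in Claim~\ref{cl:dp}. The partial injections of the children, together with the arcs inside $U$, determine both the partial injection at $t$ and the number of newly enclosed cycles. So each entry is a signed sum of $O(1)$ products of entries of the children, and the determinant is obtained from the root in the same way.

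The table depends only on $V_t$, $I_t$ and the edges incident on $I_t$, and it is trivial when $I_t=\emptyset$. Hence Claims~\ref{cl:static} and~\ref{cl:affected} still hold. We run the algorithms of Section~\ref{sec:upper} with these tables, applying Lemma~\ref{lm:residue} to absolute values, and compare the determinant with zero. The determinant has $O(n)$ bits, so the error bound~(\ref{eq:error}) is unchanged. \qed

\end{document}
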